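\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\bar\varepsilon}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}

\title{Bi-Lipschitz embeddings of non equiregular sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
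\maketitle

\begin{abstract}
We determine which real analytic sub-Riemannian manifolds admit, on compact sets, a bi-Lipschitz embedding in a Euclidean space. We first attach a graded nilpotent group to every conical blow-up of the manifold, the base point being allowed to move, and show that an embedding in a uniformly convex Banach space forces the first layer of this group to be central. We then prove that this condition produces an embedding in finite dimension. The same criterion holds for smooth structures of dimension at most three. In particular every compact almost-Riemannian surface embeds, and so do the compact subsets of all analytic structures of Grushin type.
\end{abstract}

\tableofcontents

\section{Introduction}

This work is concerned with the problem of recognizing the metric spaces which are bi-Lipschitz equivalent to a subset of some $\R^N$ (see \cite{heinonen}). We consider it for sub-Riemannian manifolds, that is, for the distance $d$ defined on a manifold $M$ by bracket generating vector fields $X_1,\dots,X_m$ whose rank may vary. Throughout the paper, \emph{to embed} means to admit a bi-Lipschitz embedding.

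A subset of $\R^N$ is doubling, and Assouad \cite{assouad} proved that a doubling space embeds once its distance is raised to a power less than one. Sub-Riemannian geometry showed that this power cannot be removed: as Semmes \cite{semmes} observed, Pansu's differentiation theorem \cite{pansu} prevents the Heisenberg group from embedding. The obstruction persists for uniformly convex targets \cite{ck,ln}. Lang and Plaut \cite{lp} asked whether every doubling subset of a Hilbert space embeds in finite dimension, and a counterexample has recently been announced \cite{openai}.

For equiregular manifolds the problem has a short answer. The tangent cones are Carnot groups, so only Riemannian structures embed. The whole question is therefore about the singular points of structures which are Riemannian on a dense open set. Seo \cite{seo} showed that the Grushin plane embeds, which raised the question of the other singular distributions. Wu \cite{wu1} embedded the Grushin plane in $\R^3$, and further positive results concern Grushin planes and spaces with power coefficients \cite{rv,wu2} and conformal deformations of the Euclidean metric \cite{romney}. We also mention \cite{clvz} on submanifolds of the Heisenberg group. These works rely on explicit descriptions of the distance. We know of no general criterion, even for surfaces.

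Our aim is to give such a criterion. Rescale the distance by factors $1/r_i\to\infty$ around a convergent sequence of points $x_i$. By a theorem of Mohsen \cite{mohsen}, the limits are quotients $H\backslash G$ of a free Carnot group. When $H$ is invariant under dilations we speak of a \emph{limit cone}, and we call \emph{core} of the cone the graded group $H\backslash N(H)$, where $N(H)$ is the normalizer. We prove that, for a real analytic structure, the following properties are equivalent (Theorem~\ref{main}):
\begin{itemize}
\item compact subsets of $M$ embed in Euclidean spaces;
\item compact subsets of $M$ embed in uniformly convex Banach spaces;
\item in the core of every limit cone, the first layer is central.
\end{itemize}
Thus the question of Lang and Plaut has a positive answer in this class. The equivalence also holds for smooth structures of dimension at most three. On surfaces the third property is automatic, and in dimension three it becomes an inequality for the volume of balls (Corollaries~\ref{surf} and~\ref{three}). For smooth structures of higher dimension we obtain a necessary condition and a sufficient one, and the necessary one alone is not enough (Example~\ref{flat}).

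The starting point is the method used by Ghezzi and Jean \cite{gj} to study the Hausdorff volume near singular points, which builds on \cite{nsw,jean}. They read the geometry from the determinants of $n$-tuples of brackets, sorted by total length, and obtain uniform constants by working in a frame of maximal determinant, where Cramer's rule bounds all coefficients. They also show that the tangent cone to an equisingular submanifold is a graded group; our cores are the counterpart of these groups. Here the frames of maximal determinant show that the deviation $\eps(x,r)$ of the structure from a cone is summable over dyadic scales, to any positive power and uniformly in $x$ (Proposition~\ref{sum}). This is reminiscent of quantitative stratification \cite{cn}. It allows us to add up one map for each scale, as Assouad does, without changing the distance, provided the map at scale $r$ has horizontal derivative at most a power of $\eps(\cdot,r)$. Scales which are far from conical are handled by a Whitney type construction in the spirit of \cite{seo}. The main work concerns the conical scales.

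The paper is organized as follows. Section~\ref{defs} introduces the rescaled structures and the limit cones. In Section~\ref{crit} we state the criterion, prove its necessity, and reduce its sufficiency to a quantitative condition. The embedding is built in Sections~\ref{noncon} and~\ref{con}. Section~\ref{appl} contains applications and examples. The appendix proves Proposition~\ref{box}, a ball-box estimate for boxes which are very long in some horizontal directions.

\section{Definitions}\label{defs}

\subsection{Sub-Riemannian manifolds at a given scale}

Let $M$ be a connected manifold of dimension $n$, and let $X_1,\dots,X_m$ be smooth vector fields whose brackets of length at most $s$ span every tangent space. A path is \emph{horizontal} if $\dot\gamma=\sum u_i(t)X_i(\gamma)$ for an integrable control $u$, and $d(x,y)$ is the infimum of $\int|u|$ over the horizontal paths from $x$ to $y$. The structure is \emph{analytic} if $M$ and the $X_i$ are real analytic.

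\begin{remark}
Embeddability of compact sets in Euclidean spaces is a local property: extend finitely many local embeddings to Lipschitz maps, and add a smooth embedding of $M$. So nothing is lost by assuming that the step is bounded and that the $X_i$ are globally defined.
\end{remark}

Let $\fg=\fg_1\oplus\dots\oplus\fg_s$ be the free nilpotent Lie algebra of step $s$ with generators $e_1,\dots,e_m$, let $\delta_r$ be its dilations and $G$ its simply connected group. Complete the generators to a basis $(e_i)$ made of iterated brackets, of lengths $w_i$, and declare it orthonormal. Substituting the $X_i$ for the generators gives a linear map $a\mapsto X_a$ on $\fg$. For $r>0$ set
$$
X^r_a=X_{\delta_ra},\qquad P_{x,r}a=X_a^r(x),\qquad \fh(x,r)=\ker P_{x,r}=\delta_{1/r}\fh(x,1).
$$
The norms $|Y|_r=\min\{|a| : P_{x,r}a=Y\}$ define a Riemannian metric on $M$, with distance $d_r$ and open balls $B_r(x,\rho)$. Note that $r|Y|_r$ is non increasing in $r$.

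The subspace $\fh(x,r)$ belongs to the Grassmannian $\Gr$ of subspaces of codimension $n$. For $\fh\in\Gr$ let $\Pi_\fh$ be the orthogonal projection onto $\fh^\perp$. We use the distance
$$
\dist(\fh,\fh')=\|\Pi_\fh-\Pi_{\fh'}\|=\max\{\dist(a,\fh') : a\in\fh,\ |a|\le1\},
$$
for which an invertible linear map $T$ acts with Lipschitz constant at most $\|T\|\|T^{-1}\|$.

The letters $c,C$ denote positive constants which are uniform for $x$ in a given compact set and $r\le r_0$, where $r_0$ is a small power of $2$. They may change from line to line, also when $c$ is an exponent. We use the uniform Ball-Box Theorem in the following form; see \cite{nsw}, and \cite[Section~7.1]{ss} for (ii).

\begin{theorem}[Nagel, Stein, Wainger]\label{nsw}
Uniformly for $x$ in a compact set and $r\le r_0$:
\begin{itemize}
\item[(i)] if $d_r(x,y)\le1$, then $d(x,y)\le Cr$;
\item[(ii)] there is a diffeomorphism $\psi_{x,r}$ from a neighborhood of $x$ onto the unit ball of $\R^n$, sending $x$ to $0$, in which the fields $X^r_a$, $|a|\le 1$, are bounded in $C^1$ and $|\cdot|_r$ is equivalent to the Euclidean norm.
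\end{itemize}
\end{theorem}

Since $d_{tr}\le t^{-s}d_r$ for $t\le1$, point (i) gives
\begin{equation}\label{ddr}
c\min\big(1,d(x,y)/r\big)^s\le d_r(x,y)\le d(x,y)/r .
\end{equation}
By (ii), $\psi_{x,r}$ is uniformly bi-Lipschitz on a ball $B_r(x,c)$, a $d_r$-ball of radius $4$ contains at most $C(\rho)$ points at mutual distance $\ge\rho$, and $y\mapsto\fh(y,r)$ is $C$-Lipschitz for $d_r$.

Brackets of length greater than $s$ are combinations of the $X_{e_i}$ with smooth coefficients. Hence
\begin{equation}\label{struct}
[X^r_a,X^r_b](x)=P_{x,r}\big([a,b]+rE_{x,r}(a,b)\big),
\end{equation}
where $E_{x,r}$ is bilinear, smooth in $x$ and uniformly bounded. Set $J(v)=\int_0^1e^{-t\ad v}dt$.

\begin{lemma}\label{transport}
Let $v\in\fg$, $|v|\le1$, and $y=\exp(X^r_v)(x)$. There is a linear map $T=e^{-\ad v}+O(r)$ such that
$$
d\exp(X_v^r)\circ P_{x,r}=P_{y,r}\circ T,\qquad\text{and hence}\qquad \fh(y,r)=T\fh(x,r).
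$$
The differential of $y$ with respect to $v$ is $P_{y,r}(J(v)+O(r))$. If $v\in\fg_1$, $|v|\le L$ and $1\le L\le r_0/r$, the first statement holds with $T=e^{-\ad v}+O(L^sr)$.
\end{lemma}

\begin{proof}
Let $\gamma(t)=\exp(tX_v^r)(x)$ and let $a(t)$ solve $\dot a=-[v,a]-rE_{\gamma(t),r}(v,a)$. By \eqref{struct}, the vector $P_{\gamma(t),r}a(t)$ is transported by the flow. We set $Ta(0)=a(1)$ and apply Gronwall's lemma. The second statement follows by variation of constants. For the last one, apply the first at scale $Lr$ and conjugate by $\delta_L$.
\end{proof}

\subsection{Limit cones and their cores}

Let $\Gr_0\subset\Gr$ be the compact set of graded subspaces. We measure the deviation from a cone by
$$
\eps(x,r)=r+\dist(\fh(x,r),\Gr_0).
$$
This function is $C$-Lipschitz in $x$ for $d_r$. For $\fh\in\Gr$ and $v\in\fg$, set
$$
A_\fh v=\Pi_\fh\circ\ad v\circ(1-\Pi_\fh),
$$
and let $|A_\fh v|$ be the Hilbert--Schmidt norm. The kernel of $A_\fh$ is the normalizer of $\fh$. The bracket of two fields vanishing at $x$ vanishes at $x$, so \eqref{struct} gives
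\begin{equation}\label{subalg}
|A_{\fh(x,r)}a|\le Cr|a|\qquad\text{for } a\in\fh(x,r).
\end{equation}

Suppose that $x_i$ converges in $M$, $r_i\to0$ and $\fh(x_i,r_i)\to\fh$. By \eqref{subalg}, $\fh$ is a subalgebra; let $H=\exp\fh$. The left-invariant fields $e_1,\dots,e_m$ define a sub-Riemannian distance on $H\backslash G$. Mohsen \cite{mohsen} proved that $(M,d/r_i,x_i)$ converges to $(H\backslash G,H)$ in the pointed Gromov--Hausdorff sense. For a fixed base point this is the theorem of Bella\"iche \cite{bellaiche}.

\begin{definition}
A \emph{limit cone} of $M$ is a limit $\fh$ as above which is graded. If $\fn$ is its normalizer, the \emph{core} of $\fh$ is the graded group $H\backslash\exp\fn$, with Lie algebra $\fn/\fh$.
\end{definition}

The group $\exp\fn$ acts on $H\backslash G$ on the left by isometries, and $\delta_r$ multiplies distances by $r$. So the core inherits a left-invariant homogeneous distance. It need not be generated by its first layer. For the Grushin plane $\partial_x$, $x\partial_y$ at the origin, the core is the line $x=0$, of weight two.

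\section{The embedding criterion}\label{crit}

In this section we state the main result and prove it, except for the construction of the embedding.

\subsection{Statement}

Consider the following condition, which says that the first layer of every core is central.
\begin{description}
\item[(C)] For every limit cone $\fh$, with normalizer $\fn$, one has $[\fn\cap\fg_1,\fn]\subset\fh$.
\end{description}

\begin{theorem}\label{main}
Let $M$ be a sub-Riemannian manifold which is analytic, or smooth of dimension at most three. The following are equivalent:
\begin{itemize}
\item[(i)] every compact subset of $(M,d)$ embeds in some $\R^N$;
\item[(ii)] every compact subset of $(M,d)$ embeds in a uniformly convex Banach space;
\item[(iii)] condition {\rm(C)} holds.
\end{itemize}
\end{theorem}

The construction uses a quantitative form of (C).
\begin{description}
\item[(H)] For every compact set there are $C>0$ and $\alpha\in(0,1]$ such that, for $x$ in this set, $r\le r_0$ and $\fh=\fh(x,r)$,
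$$
|\Pi_\fh[u,v]|\le C\big(\eps(x,r)+|A_\fh u|+|A_\fh v|\big)^\alpha\qquad \forall\,u\in\fg_1,\ v\in\fg,\ |u|,|v|\le1 .
$$
\end{description}

\begin{theorem}\label{emb}
If a smooth sub-Riemannian manifold satisfies {\rm(H)}, each of its compact subsets embeds in some $\R^N$.
\end{theorem}

The proof occupies Sections~\ref{noncon} and~\ref{con}. Since (i) clearly implies (ii), Theorem~\ref{main} follows from Theorem~\ref{emb} and the next two propositions.

\subsection{Necessity}

The argument is a differentiation of the kind used in \cite{semmes,ck,ln}, carried out in a single direction.

\begin{proposition}\label{nec}
Let $\mathbb L$ be a graded nilpotent group with a left-invariant homogeneous distance. If $\mathbb L$ embeds in a uniformly convex Banach space, its first layer is central. Consequently {\rm(ii)} implies {\rm(C)} for every smooth structure.
\end{proposition}

\begin{proof}
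Let $F$ be an embedding, and suppose that a vector $u$ of the first layer is not central. Choose $g$ such that the polynomial curve $t\mapsto e^{-tu}ge^{tu}$ is not constant. It is then unbounded. For $T,\eta>0$ and $x\in\mathbb L$ put $g_\eta=\delta_\eta g$ and
$$
\Delta_\eta(x)=\big(F(xg_\eta e^{\eta Tu})-F(xe^{\eta Tu})\big)-\big(F(xg_\eta)-F(x)\big).
$$
Then $\|\Delta_\eta(x)\|\ge\eta\,\big(c\,d(e^{-Tu}ge^{Tu},1)-Cd(g,1)\big)\ge\eta$ for a suitable fixed $T$.

On the other hand, each curve $t\mapsto F(xe^{tu})$ is Lipschitz and the target has the Radon--Nikodym property. So $F'(x)=\frac{d}{dt}F(xe^{tu})|_{t=0}$ exists almost everywhere on each of these lines, it is bounded and strongly measurable, and
$$
\eta^{-1}\Delta_\eta(x)=\int_0^T\big(F'(xg_\eta e^{\eta tu})-F'(xe^{\eta tu})\big)\,dt .
$$
Right translations are continuous in $L^1_{\rm loc}$, so the right-hand side tends to $0$ in $L^1_{\rm loc}$ as $\eta\to0$. This is a contradiction.

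Under (ii), an ultralimit of rescaled embeddings embeds every limit $H\backslash G$, and thus every core, in an ultrapower of the target. This ultrapower is again uniformly convex.
\end{proof}

\subsection{From (C) to (H)}

We use the \L ojasiewicz inequality \cite[Theorem~6.4]{bm}: if $f,g$ are continuous subanalytic functions on a compact subanalytic set and $f$ vanishes wherever $g$ does, then $|f|\le C|g|^\alpha$ for some $C,\alpha>0$.

\begin{proposition}\label{loj}
If $M$ is analytic, or if $n\le3$, then {\rm(C)} implies {\rm(H)}.
\end{proposition}

\begin{proof}
Let $M$ be analytic and let $x$ range in a closed coordinate ball. The set of triples $(x,r,\fh(x,r))$ with $0<r\le 1$ is defined by $P_{x,r}(1-\Pi_\fh)=0$. So it is semianalytic, and its closure is a compact subanalytic set. On the product of this closure with the unit balls of $\fg_1$ and $\fg$ take
$$
f=|\Pi_\fh[u,v]|,\qquad g=r+\dist(\fh,\Gr_0)+|A_\fh u|+|A_\fh v| .
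$$
Where $g=0$, $\fh$ is a limit cone and $u,v\in\fn$, so $f=0$. This gives (H).

Let now $n\le3$. Nilpotent Lie algebras of dimension at most two are abelian. So a graded subalgebra $\fh\in\Gr$ violates $[\fn\cap\fg_1,\fn]\subset\fh$ exactly when $n=3$, $\fh$ is an ideal and $\fg/\fh$ is the Heisenberg algebra. Let $\mathcal H$ be the set of these $\fh$. For $n=3$ it consists of the graded ideals which meet $\fg_1$ in codimension two, so it is compact and semialgebraic. By (C) and compactness there is $\delta>0$ such that $\eps(x,r)<\delta$ implies $\dist(\fh(x,r),\mathcal H)\ge\delta$. Apply the inequality for $\fh$ in the set $\{\dist(\cdot,\mathcal H)\ge\delta\}$, with the same $f$ and with
$$
g=\max\{|A_\fh a| : a\in\fh,\ |a|\le1\}+\dist(\fh,\Gr_0)+|A_\fh u|+|A_\fh v| .
$$
By \eqref{subalg} we obtain (H) when $\eps(x,r)<\delta$. It is trivial otherwise.
\end{proof}

\section{Non conical scales}\label{noncon}

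We now fix the compact set $K$ to be embedded, and compact sets $K\subset K_1\subset K_2\subset K_3$, each in the interior of the next. The constants refer to $K_3$. Everything built at scale $r$ around a point stays within $d$-distance $Cr^{1/2}$ of it. We take $r_0$ so small that such a displacement leads from each of these sets at most into the next. Condition (H) is not used in this section.

\subsection{Counting scales with determinants}

For a set $I$ of $n$ indices let $|I|=\sum_{i\in I}w_i$ and $\nu_I(x)=|\det(X_{e_i}(x))_{i\in I}|$, the determinant being taken with respect to a smooth positive density $\mu$.

\begin{proposition}\label{sum}
For every $\gamma>0$ there is $C_\gamma$ such that $\sum_{j\ge0}\eps(x,2^{-j})^\gamma\le C_\gamma$ for all $x$.
\end{proposition}

\begin{proof}
Given $r$, choose $I$ maximizing $\nu_I(x)r^{|I|}$. By Cramer's rule, $\fh(x,r)$ has the basis
$$
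e_l-\sum_{i\in I}c_{il}e_i\quad(l\notin I),\qquad |c_{il}|=\frac{\nu_{I'}(x)r^{|I'|}}{\nu_I(x)r^{|I|}}\le1,\qquad I'=(I\setminus\{i\})\cup\{l\}.
$$
Deleting the terms with $w_i\ne w_l$, that is with $|I'|\neq|I|$, we get a basis of a graded subspace. Therefore
$$
\dist(\fh(x,r),\Gr_0)\le C\sum_{I,I'}\min\big(t_{II'},t_{II'}^{-1}\big),\qquad t_{II'}=\frac{\nu_{I'}(x)}{\nu_I(x)}\,r^{|I'|-|I|},
$$
where the sum now runs over all pairs with $|I|\ne|I'|$ and nonzero determinants. For each pair, the sum over dyadic $r$ of the $\gamma$-th powers is at most $2/(1-2^{-\gamma})$.
\end{proof}

\subsection{The first map}

\begin{proposition}\label{first}
For every small $\delta>0$ there is a Lipschitz map $F_\delta$ from $(M,d)$ to a Euclidean space with the following property. If $x\in K$, $r\le r_0$ is dyadic, $\eps(x,r)\ge\delta$ and $d_r(x,y)\le1$, then
$$
|F_\delta(x)-F_\delta(y)|\ge c\,r\,d_r(x,y),
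$$
where $c$ does not depend on $\delta$.
\end{proposition}

\begin{proof}
Choose $\rho$ so small that $\psi_{p,r}$ is bi-Lipschitz on $B_r(p,3\rho)$, and that $\eps(\cdot,r)$ varies by at most $\delta/2$ over $d_r$-distance $6\rho$. For each dyadic $r\le r_0$ take a maximal $\rho$-separated subset, for $d_r$, of $\{x\in K : \eps(x,r)\ge\delta\}$. To each of its points $p$ attach the ball $B=B_r(p,3\rho)$ and the map
$$
f_B=r\chi_B\cdot(1,\psi_{p,r}),\qquad \chi_B=\max\big(0,\min(1,3-d_r(p,\cdot)/\rho)\big).
$$
This map vanishes outside $B$ and is $C/\rho$-Lipschitz for $d$.

List the balls by non increasing scale. If an earlier ball $B_{r'}(p',3\rho)$ meets $B_r(p,3)$, then $d_{r'}(p,p')\le3\rho+3r/r'$. Hence either $r\le r'\le r/\rho$ or $\eps(p,r')\ge\delta/2$. By Proposition~\ref{sum} this leaves a number of scales bounded in terms of $\delta$, and each of them contributes a bounded number of balls. So finitely many colors suffice to give each ball a color different from those of the earlier balls meeting $B_r(p,3)$. Balls of the same color are disjoint, so the sum of the $f_B$ over one color is Lipschitz. These sums are the components of $F_\delta$.

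Let $x,y,r$ be as in the statement. Choose $B=B_r(p,3\rho)$ with $d_r(p,x)<\rho$, and let $f$ be the component of its color. Then $f(x)=r(1,\psi_{p,r}(x))$. If $y\in B$, then $f(y)=f_B(y)$ and $|f(x)-f(y)|\ge cr|\psi_{p,r}(x)-\psi_{p,r}(y)|$. If $y\notin B$, a ball of this color containing $y$ has scale at most $r/2$. In that case the first coordinates of $f(x)$ and $f(y)$ differ by at least $r/2$.
\end{proof}

Let $x,y\in K$ with $\ell=d(x,y)\le r_0$. Fix a horizontal path $\gamma_{xy}$ joining them, of length at most $2\ell$. Let $\bar u\in\fg_1$ be the integral of its control, and set
$$
h_{xy}(r)=\dist(\bar u,\fh(x,r))=r\,|X_{\bar u}(x)|_r .
$$
This is the horizontal part of the displacement from $x$ to $y$, as seen at scale $r$.

\begin{lemma}\label{displ}
The function $h=h_{xy}$ is non increasing and $h(r)-h(2r)\le C\ell\,\eps(x,r)$. For $\ell\le r\le r_0$,
$$
c\,h(r)-C\ell^2/r\le r\,d_r(x,y)\le C\,h(r)+C\ell^2/r .
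$$
\end{lemma}

\begin{proof}
Monotonicity is that of $r|\cdot|_r$. The map $\delta_{1/2}$ is Lipschitz on $\Gr$ and fixes each point of $\Gr_0$, so $\dist(\fh(x,r),\fh(x,2r))\le C\eps(x,r)$. The last inequalities are trivial unless $\ell/r$ is small. In that case, integrating the equation of $\gamma_{xy}$ in the chart $\psi=\psi_{x,r}$ gives $\psi(y)=d\psi(X_{\bar u}(x))+O(\ell^2/r^2)$.
\end{proof}

\section{Conical scales}\label{con}

From now on we assume (H). The pairs which $F_\delta$ fails to separate will be separated by the following maps.

\begin{proposition}\label{second}
There are constants $\kappa_0,\eta_0\in(0,1)$, $c$, $C$, $N$ and, for every $r\le r_0$, a map $f_r:M\to\R^N$ such that:
\begin{itemize}
\item[(i)] $|f_r|\le1$, and $f_r$ is $C$-Lipschitz for $d_r$;
\item[(ii)] along a horizontal path $\gamma$ in $K_1$ with control $u$, one has $r\,|\frac{d}{dt}f_r(\gamma)|\le C\eps(\gamma,r)^c|u|$ almost everywhere;
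\item[(iii)] $|f_r(x)-f_r(y)|\ge c$ whenever $x,y\in K$ and $\ell=d(x,y)$ satisfy
$$
\kappa_0r/2<\ell\le\kappa_0r,\qquad \eps(x,r),\ \eps(y,r)\le\eta_0,\qquad h_{xy}(r)\le\eta_0\ell .
$$
\end{itemize}
\end{proposition}

The proof is given in Section~\ref{onescale}. Until then $r$ is fixed, and we write $\eps(y)$, $P_y$, $\fh_y$ for $\eps(y,r)$, $P_{y,r}$, $\fh(y,r)$. Tangent vectors are measured with $|\cdot|_r$.

\subsection{Long boxes}

Fix $p\in K_2$ and $\lambda\in(0,1)$. Let $\fh\in\Gr_0$ be nearest to $\fh_p$, and write $\Pi=\Pi_\fh$, $A=A_\fh$. Since $\dist(\fh,\fh_p)\le\eps(p)$, the inequality of (H) holds for $\fh$, with $\eps(x,r)$ replaced by $\eps(p)$. Split
$$
\fh^\perp=V_1\oplus V',\qquad V_1\subset\fg_1,\qquad V'\subset\fg_2\oplus\dots\oplus\fg_s,
$$
write $v=\xi+z$ accordingly, and let $\Pi_1$ be the orthogonal projection of $\fg$ onto $V_1$. The map $A$ sends distinct layers to orthogonal subspaces. Choose an orthonormal basis $u_1,\dots,u_k$ of $V_1$ such that the $Au_i$ are orthogonal and the numbers $\theta_i=|Au_i|$ are non decreasing. Set
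$$
\beta=\frac{\alpha}{8sn},\qquad L_i=\max\big(1,\min(\lambda^{-1},\theta_i^{-\beta})\big),\qquad \|v\|=\max\big(|\xi_1|/L_1,\dots,|\xi_k|/L_k,|z|\big),
$$
where $\xi=\sum\xi_iu_i$. Thus $L_i$ is large when $u_i$ almost normalizes $\fh$. On the box $Q=\{v\in\fh^\perp : \|v\|\le\kappa\}$ we define
$$
\Phi(v)=\exp(X^r_z)\circ\exp(\xi_kX^r_{u_k})\circ\dots\circ\exp(\xi_1X^r_{u_1})(p).
$$
It matters that the longest flows are applied first.

For $z\in V'$, the map $\Pi J(-z)$ is a unipotent automorphism of $V'$. So we can define $S_z:\fg\to\fh^\perp$ by
\begin{equation}\label{defS}
S_za=\dot\xi+\dot z\quad\Longleftrightarrow\quad \dot\xi+\Pi J(-z)\dot z=\Pi e^{\ad z}a .
\end{equation}
For $|z|\le1$, $S_z$ and its derivative in $z$ are bounded in terms of $\fg$ alone. Iterating the inequality $|\Pi[v,a]|\le|Av||a|+C|v||\Pi a|$ gives, for $|v|\le1$,
\begin{equation}\label{iter}
|\Pi(e^{t\ad v}a-a)|\le C|t|(1+|t|)^s\big(|Av||a|+|\Pi[v,a]|\big).
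\end{equation}
Together with (H), this shows that for $u\in\fg_1$ and $|u|,|z|\le1$,
\begin{equation}\label{estS}
|S_zu-\Pi u|\le C\big(\eps(p)+|Az|+|Au|\big)^\alpha,\qquad\text{and}\qquad |S_zu|\le C|Az|\ \text{ if }u\in\fh .
\end{equation}

\begin{proposition}\label{box}
There are positive constants $\kappa,\lambda_*,\omega,c,C$ with the following property. If $\lambda\le\lambda_*$ and $\eps(p)\le\lambda^\omega$, then $\Phi$ is injective on $Q$. Moreover, for $v=\xi+z\in Q$, $y=\Phi(v)$ and $\beps=\eps(y)+\eps(p)$:
\begin{itemize}
\item[(i)] $d\Phi_v$ and its inverse have norm at most $2$, for the Euclidean norm of $\fh^\perp$;
\item[(ii)] $|Av|+\dist(\fh_y,\fh)\le C\beps^{\,c}$ and $\eps(y)\le C(|Av|+\eps(p))^c$;
\item[(iii)] $d\Phi_v^{-1}P_y=S_z+O(\beps^{\,c})$ and $\Pi_1d\Phi_v^{-1}P_y=\Pi_1+O(\eps(p)^c)$.
\end{itemize}
\end{proposition}

The proof is in the appendix. The statement remains true, with the same $c$ and $C$, if $\kappa$ and $\lambda_*$ are decreased or $\omega$ is increased.

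\subsection{Weighted distances}

Let $b>0$ be a small constant. Denote by $D_\lambda$ the length distance defined by the continuous family of norms
$$
|Y|_{(\lambda)}=\inf\big\{(\lambda+\eps(y)^b)|u|+|a| : Y=P_y(u+a),\ u\in\fg_1,\ a\in\fg\big\}.
$$
It is non decreasing in $\lambda$, and $\lambda d_r\le D_\lambda\le d_r$. Functions which are Lipschitz for $D_\lambda$ have small horizontal derivative where $\eps$ is small. We show that they still separate points in the $z$ directions.

\begin{lemma}\label{weighted}
The constants $b,\kappa,\omega$ and a constant $\kappa_1\in(0,1)$ can be chosen so that, under the hypotheses of Proposition~\ref{box}, the ball $\{D_\lambda(p,\cdot)<\kappa_1\}$ lies in $\Phi(Q)$, and any two of its points $y=\Phi(\xi+z)$, $y'=\Phi(\xi'+z')$ satisfy
$$
|z-z'|\le C D_\lambda(y,y')+C\big(\eps(y)+\eps(y')+\eps(p)\big)^c .
$$
\end{lemma}

\begin{proof}
Let $\tau_i$ be the truncation of $\xi_i$ to the interval $[-\kappa^2\theta_i,\kappa^2\theta_i]$. Put $\tau=\sum\tau_iu_i$ and
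$$
\tilde v=v-S_z\tau .
$$
We fix $\kappa$ so small that $|S_z\tau|\le\kappa/2$. Since $\tau_i^2\le\theta_i|\xi_i|\le|Av|$, Proposition~\ref{box}(ii) also gives $|\tau|\le C\beps^{\,c}$. We claim that along any Lipschitz path $y(t)$ in $\Phi(Q)$,
\begin{equation}\label{calib}
\Big\|\frac{d\tilde v}{dt}\Big\|\le C|\dot y|_{(\lambda)}\quad\text{almost everywhere}.
\end{equation}

Let $\pi$ be the orthogonal projection onto the span of the $u_i$ with $|\xi_i|<\kappa^2\theta_i$. Almost everywhere,
$$
\frac{d\tilde v}{dt}=\dot v-S_z\pi\dot\xi-(\partial_{\dot z}S_z)\tau=:\mathcal L\dot y,
$$
and the linear map $\mathcal L$ is uniformly bounded. So it suffices to estimate $\mathcal LP_yu$ for a unit vector $u\in\fg_1$. By Proposition~\ref{box}(iii),
$$
\mathcal LP_yu=S_z(u-\pi u)+O(\beps^{\,c}).
$$
The vector $u-\pi u$ is a combination of an element of $\fh\cap\fg_1$ and of the $u_i$ with $|\xi_i|\ge\kappa^2\theta_i$. By \eqref{estS}, the first contributes $O(\beps^{\,c})$. For the others we have $\theta_i^2\le\kappa^{-2}|Av|\le C\beps^{\,c}$. Hence $S_zu_i=u_i+O(\beps^{\,c})$ by \eqref{estS}, while $\|u_i\|=1/L_i\le\lambda+\theta_i^\beta$. Altogether
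$$
\|\mathcal LP_yu\|\le C(\lambda+\beps^{\,c}).
$$
We take for $b$ this last exponent and require $\omega\ge1/b$, so that $\eps(p)^b\le\lambda$. This proves \eqref{calib}.

On $\partial Q$ we have $\|\tilde v\|\ge\kappa/2$. So, for $\kappa_1$ small, a path from $p$ which leaves the interior of $\Phi(Q)$ has weighted length at least $4\kappa_1$. In particular, almost minimizing paths from $y$ to $y'$ stay in $\Phi(Q)$. We integrate \eqref{calib} along them and use $|\tilde v-v|\le C\beps^{\,c}$ at both ends.
\end{proof}

We next sort the points according to the size of $\eps$. Set
$$
\lambda_j=2^{-2^j},\qquad D_j=D_{\lambda_j},\qquad E_j=\{y\in M : \eps(y)\le\lambda_j^\omega\},\qquad E_j'=\{y\in E_j : d_r(y,E_{j+1})\ge\lambda_j\},
$$
and let $U_j(p,\rho)$ be the open ball for $D_j$. Since $\eps\ge r$, the set $E_j$ is empty for large $j$. Moving from each $E_j$ to the next for as long as possible, we see that
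\begin{equation}\label{descent}
\text{every point of $E_j$ is within $d_r$-distance $2\lambda_j$ of some $E'_{j'}$ with $j'\ge j$.}
\end{equation}

\begin{lemma}\label{packing}
If $\omega$ is large enough, then for every $\rho>0$ there is $j_0$ such that, for $j\ge j_0$ and $p\in E_j\cap K_2$:
\begin{itemize}
\item[(i)] the set $E_j\cap U_j(p,\kappa_1)$ contains at most $C(\rho)$ points at mutual $D_j$-distance $\ge\rho$;
\item[(ii)] the ball $U_j(p,\kappa_1)$ meets $E'_l$ for at most $C$ values of $l\in[j_0,j]$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the box at $p$ with $\lambda=\lambda_j$. It contains $U_j(p,\kappa_1)$.

(i) Let $\Phi(v),\Phi(v')\in E_j$. By Proposition~\ref{box}(ii), $|Av|$ and $|Av'|$ are $O(\lambda^{c\omega})$. The same then holds on the segment $[v,v']$, and so $\eps=O(\lambda^{c\omega})$ on its image. Let $\zeta=\xi'-\xi$, so that $|\zeta|\le C/\lambda$ and $|A\zeta|=O(\lambda^{c\omega})$. Apply \eqref{estS} to $\lambda\zeta/C$ and use Proposition~\ref{box}(iii). For $\omega$ large we obtain, along the segment, $d\Phi(\zeta)=P_y\zeta+O(\lambda)$ and $\eps^b=O(\lambda)$. Hence
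$$
D_j(\Phi(v),\Phi(v'))\le C\big(\lambda|\xi-\xi'|+|z-z'|+\lambda\big).
$$
The pair $(\lambda\xi,z)$ ranges in a bounded set. So (i) holds as soon as $C\lambda_{j_0}\le\rho/2$.

(ii) Let $j_1$ be a large constant. Suppose that $j_0\le l\le j-j_1$ and that $A|_{\fh^\perp}$ has no singular value in $[\lambda_{l+j_1},\lambda_l]$. We show that no point $y=\Phi(v)\in E_l$ belongs to $E'_l$.

For $\omega$ large we have $|Av|\le C\lambda_l^4$. Let $v'$ be the orthogonal projection of $v$ onto the span of the singular vectors with singular value less than $\lambda_{l+j_1}$. Then $|v-v'|\le C\lambda_l^3$. This projection deletes some coordinates $\xi_i$ and acts on $z$ as an orthogonal projection, so $v'\in Q$. For the remaining coordinates $\theta_i|\xi_i|\le\theta_i^{1-\beta}$, and therefore $|Av'|\le C\lambda_{l+j_1}^{1/2}$. Since $\eps(p)\le\lambda_{l+j_1}$, Proposition~\ref{box}(ii) gives
$$
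\eps(\Phi(v'))\le C\lambda_{l+j_1}^{c}\le\lambda_{l+1}^\omega
$$
if $j_1$ is large. Thus $d_r(y,E_{l+1})\le C\lambda_l^3<\lambda_l$ for $j_0$ large, and $y\notin E_l'$.

Each of the $n$ singular values lies in at most $j_1+1$ of the above intervals. Hence at most $(n+1)(j_1+1)$ values of $l$ remain.
\end{proof}

\subsection{The map at one scale}\label{onescale}

\begin{proof}[Proof of Proposition~\ref{second}]
Set $\kappa_0=\kappa_1/16$. We shall fix $\rho\le\kappa_1/32$ at the end, then $j_0$ so large that Lemma~\ref{packing} applies and $2\lambda_{j_0}\le\rho$, and then $\eta_0\le\lambda_{j_0}^\omega$.

For each $j\ge j_0$ choose a maximal $\rho$-separated subset of $E'_j\cap K_2$ for $D_j$. We call its points the \emph{centers of level $j$}; centers of different levels are regarded as distinct. There are finitely many centers, and we list them by non increasing level. For a center $p$ of level $j$ put
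$$
U_p=U_j(p,\kappa_1/4),\qquad \chi_p=\max\big(0,\min(1,4-D_j(p,\cdot)/\rho)\big),\qquad \varphi_p=\chi_p\prod_{p'\text{ before }p}(1-\chi_{p'}).
$$
The support of $\chi_p$ lies in $U_p$. By \eqref{descent}, for $j\ge j_0$,
\begin{equation}\label{cover}
\text{if $y\in E_j\cap K_1$, then $\chi_p=1$ near $y$ for some center $p$ of level at least $j$.}
\end{equation}

We claim that $U_p$ meets a bounded number of sets $U_{p'}$ with $p'$ before $p$. If such a $p'$ has level $j'$, then $D_{j'}(p,p')<\kappa_1/2$, because $D_{j'}\le D_j$. Let $p_*$ be the first of these centers and $j_*$ its level. All the others lie in $U_{j_*}(p_*,\kappa_1)$, so by Lemma~\ref{packing}(ii) they occupy a bounded number of levels. Two of them of the same level $j'$ are at $D_{j'}$-distance less than $\kappa_1$, and Lemma~\ref{packing}(i) proves the claim.

We can therefore color the centers with $N$ colors, $N$ independent of $r$, so that sets $U_p$ of the same color are disjoint. The components of $f_r$ are the sums of the $\varphi_p$ over each color.

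\emph{Proof of (i).} We have $\sum\varphi_p\le1$. Each $\chi_p$ is $\rho^{-1}$-Lipschitz for $d_r$, and near any point at most $N$ of them are nonzero.

\emph{Proof of (ii).} If $p$ has level $j$, then $r|\frac{d}{dt}\chi_p(\gamma)|\le\rho^{-1}(\lambda_j+\eps(\gamma)^b)|u|$. At points outside $E_{j_0}$ the function $\eps$ is bounded below and there is nothing more to prove. Let $y\in K_1\cap(E_l\setminus E_{l+1})$ with $l\ge j_0$. By \eqref{cover}, the $\varphi_p$ of level less than $l$ vanish near $y$. The others involve only levels $j\ge l$, for which $\lambda_j\le\lambda_l\le\eps(y)^{1/(2\omega)}$.

\emph{Proof of (iii).} Since $x\in E_{j_0}$, we have $\sum\varphi_p(x)=1$. So $\varphi_p(x)\ge1/N$ for some center $p$, of level $j$ say. Then $D_j(p,x)<4\rho$, and the path $\gamma_{xy}$, whose $d_r$-length is at most $2\kappa_0$, lies in $U_p$. In the box at $p$ write $x=\Phi(\xi+z)$ and $y=\Phi(\xi'+z')$. We integrate the second identity of Proposition~\ref{box}(iii) along $\gamma_{xy}$, and use Proposition~\ref{box}(ii) at $x$:
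$$
|\xi-\xi'|\le\frac{|\Pi\bar u|}{r}+C\eps(p)^c\le \frac{h_{xy}(r)}{r}+C\dist(\fh_x,\fh)+C\eps(p)^c\le C\lambda_{j_0}^c .
$$
On the other hand, by Proposition~\ref{box}(i) and \eqref{ddr},
$$
|\xi-\xi'|+|z-z'|\ge d_r(x,y)/2\ge c\kappa_0^s.
$$
So Lemma~\ref{weighted} gives $D_j(x,y)\ge c_1$ for $j_0$ large, where $c_1>0$ depends neither on $\rho$ nor on $j_0$. We fix $\rho\le c_1/8$. Then $\chi_p(y)=0$. The other functions of the color of $p$ vanish on $U_p$, and hence $|f_r(x)-f_r(y)|\ge1/N$.
\end{proof}

\subsection{Summation over the scales}

\begin{proof}[Proof of Theorem~\ref{emb}]
Let $q$ be a large integer, $\eta>0$ a small number, and $\delta=\eta^2\le r_0$. Let $F_0$ be a smooth embedding of $M$ in a Euclidean space. Define
$$
F=(F_0,F_\delta,G_1,\dots,G_q),\qquad G_i=\sum_{j\equiv i\ (\mathrm{mod}\ q),\ 2^{-j}\le r_0}2^{-j}f_{2^{-j}} .
$$
By Proposition~\ref{second}(ii) and Proposition~\ref{sum}, each $G_i$ is Lipschitz along horizontal paths in $K_1$. It is also bounded, so $F$ is Lipschitz on $K$.

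Since $F_0$ is injective, it suffices to bound $|F(x)-F(y)|$ from below when $\ell=d(x,y)$ is small. Let $r$ be the dyadic number with $\kappa_0r/2<\ell\le\kappa_0r$. Below, $c$ and $C$ depend neither on $\eta$ nor on $q$.

If $\eps(x,r)\ge\delta$ or $\eps(y,r)\ge\delta$, we conclude by Proposition~\ref{first} and \eqref{ddr}. Otherwise let $R>r$ be the first dyadic scale with $\eps(x,R)\ge\delta$. We have $R\le r_0$, since $\eps(x,r_0)\ge r_0$. If $R\le r/\eta$, the same two results give $|F_\delta(x)-F_\delta(y)|\ge c\eta^s\ell$. If $R>r/\eta$, Lemma~\ref{displ} and Proposition~\ref{sum} give
$$
h_{xy}(r)-h_{xy}(R)\le C\ell\,\delta^{1/2}\sum_{j\ge0}\eps(x,2^{-j})^{1/2}\le C\eta\ell ,
$$
and therefore
$$
|F_\delta(x)-F_\delta(y)|\ge cR\,d_R(x,y)\ge c\,h_{xy}(r)-C\eta\ell .
$$
So either $|F_\delta(x)-F_\delta(y)|\ge\eta\ell$, or $h_{xy}(r)\le C\eta\ell$.

In this last case, if $\eta$ is small, Proposition~\ref{second}(iii) gives $r|f_r(x)-f_r(y)|\ge c\ell$. Consider the other terms of the sum $G_i$ which contains $rf_r$. The smaller scales contribute at most $C2^{-q}\ell$. For a scale $r'\ge2^qr$ we have two bounds:
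\begin{align*}
r'|f_{r'}(x)-f_{r'}(y)|&\le Cr'd_{r'}(x,y)\le C\ell\,(\eta+2^{-q}),\\
r'|f_{r'}(x)-f_{r'}(y)|&\le C\ell\,\big(\eps(x,r')+\ell/r'\big)^c .
\end{align*}
The first comes from Proposition~\ref{second}(i) and Lemma~\ref{displ}, the second from Proposition~\ref{second}(ii) along $\gamma_{xy}$. We take their geometric mean and sum with Proposition~\ref{sum}. The larger scales thus contribute at most $C\ell(\eta+2^{-q})^{1/2}$. For $q$ large and $\eta$ small we obtain $|G_i(x)-G_i(y)|\ge c\ell$.
\end{proof}

\section{Applications}\label{appl}

We first make the criterion explicit in low dimension, and then test it on examples.

\subsection{Dimensions two and three}

For $n=2$ every core is abelian, so (C) always holds.

\begin{corollary}\label{surf}
Every compact subset of a smooth sub-Riemannian surface embeds in some $\R^N$. In particular every compact almost-Riemannian surface does, whatever its singular set and its tangency points.
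\end{corollary}

For $n=3$, let $\nu=\max|\det(X_i,X_j,X_k)|$ and let $B(x,r)$ be the ball for $d$. On the Riemannian region, $1/\nu$ is comparable to the density of the Hausdorff volume studied in \cite{gj}.

\begin{corollary}\label{three}
For a smooth structure of dimension three the following are equivalent:
\begin{itemize}
\item[(i)] compact subsets embed in Euclidean spaces;
\item[(ii)] no limit cone is the Heisenberg group;
\item[(iii)] $\mu(B(x,r))\le Cr^3\sup_{B(x,r)}\nu$ for small $r$, locally uniformly in $x$.
\end{itemize}
\end{corollary}

\begin{proof}
The proof of Proposition~\ref{loj} shows that (ii) is (C). By \cite{nsw}, $\mu(B(x,r))$ is comparable to $\max_I\nu_I(y)r^{|I|}$ for $y\in B(x,r)$. The numbers $\nu_I(y)r^{|I|}$ are the absolute values of the Pl\"ucker coordinates of $\fh(y,r)$. So $r^3\nu(y)/\mu(B(x,r))$ is comparable to a continuous function of $\fh(y,r)$, which vanishes exactly at the $\fh$ with $\fg_1+\fh\neq\fg$.

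Let $\fh(x_i,r_i)\to\fh$. The proof of Lemma~\ref{transport} applies equally to time dependent controls. It shows that the $\fh(y,r_i)$, $y\in B(x_i,r_i)$, accumulate exactly on the $\Ad(g^{-1})\fh$ with $g$ in the closed unit ball of $G$. Hence (iii) fails if and only if some limit $H\backslash G$ has rank at most two on its unit ball. This is the case for the Heisenberg group. Conversely, at a regular point $Hg$ of such a ball the growth vector is $(2,3)$. The subalgebras $\delta_{1/t}\Ad(g^{-1})\fh$ then converge, as $t\to0$, to an ideal with Heisenberg quotient. This ideal is a limit cone of $M$ by a diagonal argument.
\end{proof}

\subsection{Examples}

\begin{example}[Structures of Grushin type]
On $\R^n$ let $X_j=f_j(x_1,\dots,x_{j-1})\partial_j$, $j=1,\dots,n$, be bracket generating, with arbitrary analytic coefficients. We show that every compact set embeds.

Let $\fg^{(j)}$ be the span of the brackets whose largest index is $j$, and write $a=\sum a_j$ accordingly. For $a\in\fg^{(j)}$ the field $X_a$ has the form $f(x_1,\dots,x_{j-1})\partial_j$. So every limit cone is a sum of hyperplanes $\fh^{(j)}\subset\fg^{(j)}$, with $[\fg^{(j)},\fg^{(j)}]\subset\fh^{(j)}$. Let $u\in\fn$ and $u_{\le j}=u_1+\dots+u_j$. Then $\ad u_{\le j}$ preserves $\fh^{(j)}$ and acts nilpotently on the line $\fg^{(j)}/\fh^{(j)}$, so it maps $\fg^{(j)}$ into $\fh^{(j)}$. For $u,v\in\fn$ it follows that
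$$
[u,v]_j=[u_{\le j},v_j]-[v_{\le j},u_j]-[u_j,v_j]\in\fh^{(j)}.
$$
All cores are abelian, and Theorem~\ref{main} applies.
\end{example}

The obstruction need not come from a Carnot group.

\begin{example}
On $\R^4$ consider the almost-Riemannian structure
$$
\partial_w,\qquad\partial_x,\qquad w(\partial_y+x\partial_z),\qquad w^2\partial_z .
$$
It is homogeneous for the weights $(1,1,2,3)$ of $(w,x,y,z)$, and invariant under the Heisenberg group acting on $(x,y,z)$. So $\{w=0\}$ is the Heisenberg group with the grading $(1,2,3)$. Its first layer is a line, which is not central. By Proposition~\ref{nec} and scaling, no neighborhood of the origin embeds.
\end{example}

Moving base points cannot be dispensed with in (C).

\begin{example}
On $\R^3$ take $\partial_x$, $\partial_y+xy^2\partial_z$ and $(x^2+y^8)\partial_z$. The structure is Riemannian off the $z$-axis. On the axis its tangent cone is given by $\partial_x,\partial_y,x^2\partial_z$, which is of Grushin type. So the balls of all tangent cones embed. Now rescale around $(0,t,0)$ with $r=t^4$, using the coordinates $x/r$, $(y-t)/r$, $z/(r^2t^2)$. As $t\to0$ the fields converge to $\partial_x$, $\partial_y+x\partial_z$ and $0$. By Corollary~\ref{three}, no neighborhood of the origin embeds.
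\end{example}

Finally, (C) is not sufficient for smooth structures of higher dimension.

\begin{example}\label{flat}
On $\R^5$, with coordinates $(t,w,x,y,z)$, take the six fields
$$
\partial_t,\qquad\partial_w,\qquad\partial_x,\qquad\partial_y+t^2x\partial_z,\qquad w\partial_z,\qquad\phi(t)\partial_z,
$$
where $\phi$ is flat at $0$ and positive elsewhere. Here $s=2$, and only limit cones with $\fg_2\not\subset\fh$ could violate (C). The space $\fh\cap\fg_1$ lies in the kernel of the evaluation at the limit point. So, by a dimension count, such a cone lies over a point with $t=w=0$, and $\fh\cap\fg_1=\mathrm{span}(e_5,e_6)$. The bracket modulo $\fh$ is then the form $e_2^*\wedge e_5^*$, which vanishes on $\fn\cap\fg_1=\ker e_2^*$. Thus (C) holds.

If $\phi$ is replaced by $0$, the tangent cone at $p_k=(1/k,0,0,0,0)$ violates (C), because $e_3,e_4\in\fn$ and $[e_3,e_4]\notin\fh$. Hence, arbitrarily close to $p_k$, there is a finite set whose distortion in a Hilbert space exceeds $2k$. If $\phi$ is small enough near $1/k$, the distances in this set change by a factor at most $2$. Choosing $\phi$ in this way for every $k$, we get a smooth structure which satisfies (C) and in which no neighborhood of the origin embeds in a Hilbert space.
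\end{example}

\appendix
\section{Appendix}

\begin{proof}[Proof of Proposition~\ref{box}]
Put $\sigma=\eps(p)^{\alpha/2}$. The errors of the form $\eps(p)^\alpha\lambda^{-C}$ which appear below have an exponent $C$ depending only on $n$ and $s$. We take $\omega$ so large that they are $O(\sigma)$. The constants in the $O$'s do not depend on $\kappa\le1$.

\emph{Step 1: the long flows in $\fg$.} Let $T_i=e^{-\xi_i\ad u_i}$, so that $\|T_i^{\pm1}\|\le CL_i^s$. Set $\fh_0=\fh$, $\Delta_0=0$, and for $1\le j\le i\le k$,
$$
\fh_i=T_i\cdots T_1\fh,\qquad a_{ij}=T_i\cdots T_{j+1}u_j,\qquad \Delta_i=\dist(\fh_i,\fh)+\max_{j\le i}\dist(a_{ij}-u_j,\fh_i).
$$
By \eqref{iter},
$$
\dist(\fh_i,\fh)\le\dist(T_i\fh_{i-1},T_i\fh)+\dist(T_i\fh,\fh)\le CL_i^{2s}\big(\Delta_{i-1}+|\xi_i|\theta_i\big).
$$
We have $a_{ii}=u_i$. For $j<i$ write $a_{ij}-u_j=T_i(a_{i-1,j}-u_j)+(T_iu_j-u_j)$. The first term is within $CL_i^s\Delta_{i-1}$ of $\fh_i$. The second has norm at most $CL_i^s$. By \eqref{iter}, (H) and the ordering $\theta_j\le\theta_i$, it is within $CL_i^s|\xi_i|(\theta_i+\eps(p))^\alpha$ of $\fh$. Hence
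$$
\Delta_i\le CL_i^{3s}\big(\Delta_{i-1}+|\xi_i|(\theta_i+\eps(p))^\alpha\big).
$$
Since $\lambda^{-1}\ge L_1\ge\dots\ge L_k$, this gives
$$
\Delta_k\le C\sum_iL_i^{3sn}|\xi_i|\theta_i^\alpha+C\sigma .
$$
By the choice of $\beta$ we have $L_i^{3sn+1}\theta_i^{\alpha/2}\le C$. So the $i$th term is at most $C\theta_i^{\alpha/2}|\xi_i|/L_i$, and $|\xi_i|/L_i\le\min(\kappa,|\xi_i|^{\alpha/2})$. We conclude that
\begin{equation}\label{Delta}
\Delta_k\le C(\Theta+\sigma),\qquad\text{where }\ \Theta=\min\big(\kappa,|A\xi|^{\alpha/2}\big).
\end{equation}

\emph{Step 2: transfer to $M$.} Let $\fh'=e^{-\ad z}\fh_k$. We apply Lemma~\ref{transport} to each flow in $\Phi$. All the matrices involved, and their inverses, are $O(\lambda^{-s})$, and $r+\dist(\fh_p,\fh)=\eps(p)$. Hence $\dist(\fh_y,\fh')=O(\eps(p)\lambda^{-C})$ and, for $\dot v=\dot\xi+\dot z$,
\begin{equation}\label{dPhi}
d\Phi_v\dot v=P_y\Big(e^{-\ad z}\sum_j\dot\xi_ja_{kj}+J(z)\dot z+O(\eps(p)\lambda^{-C})|\dot v|\Big).
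\end{equation}
Each $a_{kj}-u_j$ is within $\Delta_k$ of a vector of $\fh_k$ of norm $O(\lambda^{-C})$. So \eqref{Delta} yields
\begin{equation}\label{dPhi2}
d\Phi_v\dot v=P_y\big(e^{-\ad z}\dot\xi+J(z)\dot z\big)+O(\Theta+\sigma)|\dot v|,\qquad \dist(\fh_y,e^{-\ad z}\fh)=O(\Theta+\sigma).
\end{equation}
In particular $d\Phi_v\dot v=P_y\dot v+O(\kappa+\sigma)|\dot v|$ and $\dist(\fh_y,\fh)=O(\kappa+\sigma)$. This proves (i) for $\kappa$ and $\lambda_*$ small.

\emph{Step 3: proof of (ii).} We have $\fh'=T\fh$, where $T=1-\ad\xi$ up to terms which raise the degree by at least two. So $\fh'$ is the graph of a map $B:\fh\to\fh^\perp$ which strictly raises the degree, and whose part of degree one is $-A\xi$. By Step~2, $\fh'$ is close to $\fh$. A graded subspace nearest to $\fh'$ is then also close to $\fh$, and it is the graph of a map $B_0$ which preserves the degree. Maps of different degrees are orthogonal, so
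$$
|A\xi|\le|B|\le|B-B_0|\le C\dist(\fh',\Gr_0)\le C(\eps(y)+\sigma).
$$
Thus $|A\xi|$, $\Theta$ and $\dist(\fh_y,\fh)$ are $O(\beps^{\,c})$.

Next, $\Pi e^{-\ad z}(1-\Pi)=-Az+O(|z||Az|)$. So $\dist(e^{-\ad z}\fh,\fh)$ is comparable to $|Az|$ for $\kappa$ small. The second estimate in \eqref{dPhi2} now gives both $|Az|\le C\beps^{\,c}$ and
$$
\eps(y)\le r+\dist(\fh_y,\fh)\le C(|Az|+\Theta+\sigma).
$$
This proves (ii).

\emph{Step 4: proof of (iii).} Let $|a|\le1$ and $S_za=\dot\xi+\dot z$. Since $e^{\ad z}J(z)=J(-z)$, definition \eqref{defS} says that $e^{-\ad z}\dot\xi+J(z)\dot z-a\in e^{-\ad z}\fh$. By \eqref{dPhi2}, $d\Phi_vS_za=P_ya+O(\Theta+\sigma)$, which is the first identity.

For the second, let $d\Phi_v\dot v=P_ya$. The vector in parentheses in \eqref{dPhi} differs from $a$ by an element of $\fh_y$ of norm $O(\lambda^{-C})$. We apply $\Pi_1$. Since $\Pi_1e^{\ad w}=\Pi_1$ for every $w$, this projection vanishes on $\fh'$ and on $J(z)V'$, and it sends $e^{-\ad z}a_{kj}$ to $u_j$. Hence $\dot\xi=\Pi_1a+O(\sigma)$.

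\emph{Step 5: injectivity.} Let $t=\lambda^{-2}$ and $R=tr$. For $\omega$ large and $\lambda_*$ small we have $R\le r_0$ and $\dist(\fh(p,R),\fh)\le t^s\eps(p)\le1/2$. The map $\Phi\circ\delta_t$ is the same composition of flows at scale $R$, and it is defined on the convex set $\delta_{1/t}Q$, of diameter $O(\lambda)$. By Theorem~\ref{nsw}(ii), its differential in the chart $\psi_{p,R}$ equals $d\psi_{p,R}\circ P_{p,R}|_{\fh^\perp}+O(\lambda)$. The first term is a constant linear map with uniformly bounded inverse. So $\Phi$ is injective on $Q$ when $\lambda_*$ is small.
\end{proof}

\end{document}
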